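\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,a4wide}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cA{{\mathcal A}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\Char{\mathop{\rm Char}\nolimits}
\def\symb{\mathop{\rm symb}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\ord{\mathop{\rm ord}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\proof{\noindent{\bf Proof}.\ }
\def\bull{\vrule height .9ex width .8ex depth -.1ex\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Converse of Holmgren's theorem for linear analytic systems and unique continuation}
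\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a real analytic hypersurface is characteristic for a system of linear partial differential equations with analytic coefficients, then near its generic points the system has a non-zero ultradistribution solution vanishing on one side of the hypersurface. Nothing is assumed about the multiplicities of the characteristics, the lower-order terms, or the numbers of equations and unknowns. Under a condition on the characteristic variety, which is sharp for a single equation, the solution can be taken in any Gevrey class of index greater than $1$. As an application we obtain a necessary and sufficient condition for unique continuation of hyperfunction solutions.
\end{abstract}

\vspace{4mm}
{\bf keywords:} null solutions, characteristic Cauchy problem, Holmgren's theorem, $D$-modules, unique continuation

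\section*{Introduction}

By Holmgren's theorem, a solution of a linear system with real analytic coefficients
\begin{equation}\label{system}
{\mathcal P}u=0,\qquad u=(u_1,\dots,u_q),
\end{equation}
which vanishes on one side of a non-characteristic hypersurface $S$ vanishes near $S$. This holds for distributions and even for hyperfunctions (see e.~g. \cite[Chapters 8, 9]{H1}).

In this paper we settle the converse question: if an analytic hypersurface $S=\{t=0\}$ is characteristic at all its points, does it carry a {\it null solution}? A null solution at $p\in S$ is a local solution with $p\in\supp u\subset\{t\geq 0\}$. The question is usually traced to Petrowsky \cite{Petrowsky}; for distribution solutions it is stated at the beginning of \cite{Igari}.

Smooth null solutions exist for operators with constant coefficients and for simple characteristics \cite[Section 5.2]{H63}. Multiple characteristics of constant multiplicity were studied by Mizohata \cite{Mizohata}, Persson \cite{Persson} and Komatsu \cite{Komatsu76}. \=Ouchi \cite{Ouchi} gave sufficient conditions which allow the multiplicity to vary. On the other hand, Baouendi and Goulaouic \cite{BG} proved that Fuchsian operators have no smooth null solutions. For these operators distribution null solutions were constructed by Igari \cite{Igari} and, for all of them and for some non-Fuchsian ones, by Mandai \cite{Mandai}. Each of these results needs a hypothesis on the operator. We know of no earlier result covering all single equations, or general overdetermined systems with variable coefficients.

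We show (Theorem~\ref{main}) that {\it for every system (\ref{system}) and every characteristic hypersurface $S$ there is an ultradistribution null solution at each point of $S$ outside a set which is locally contained in a proper analytic subset}. Neither the exceptional set nor the passage from distributions to ultradistributions can be avoided (Remarks~\ref{exceptional}, \ref{distribution}).

For smooth solutions one more condition enters. Let $(t,x)$ be local coordinates, $(\tau,\xi)$ the dual variables, and $\Char$ the complex characteristic variety. We call $S$ {\it proper} at $p$ if there is a sequence
\begin{equation}\label{proper}
(t_n,x_n;1,y_n)\in\Char,\qquad t_n\neq0,\quad (t_n,x_n)\to p,\quad y_n=O(t_n).
\end{equation}
This does not depend on the coordinates. It holds, for instance, when all the hypersurfaces $t={\rm const}$ are characteristic. We prove that at generic proper points there are null solutions in every Gevrey class of index greater than $1$, whatever the lower-order terms are. For one equation this part overlaps with the works cited above. At non-proper points the existence of smooth or distribution null solutions depends on the lower-order terms, and we do not classify these.

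In Section~\ref{bases} we replace (\ref{system}) by a standard basis along the conormal bundle of $S$. In Section~\ref{series} we study series of the form
$$\sum_\alpha \frac{x^\alpha}{\alpha!}\,\partial_t^{|\alpha|}U_\alpha(t)$$
and norms for which $\partial_t^{-1}$ is smaller than a prescribed power of $t$. This makes arbitrary lower-order terms a small perturbation. In Section~\ref{construction} we solve a selected part of the equations by contraction and deduce the other equations from the syzygies. In Section~\ref{null} the series are turned into null solutions.

Several of the tools are classical. The selection of equations follows the Riquier--Janet theory and Buchberger's criterion. Weights which imitate a monomial order come from Grauert's division theorem \cite{Grauert}; for differential operators see \cite{HN}. The realization of $\partial_t^{-1}$ by integration from a hyperplane is that of Bony and Schapira \cite{BS}.

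In Section~\ref{applications} we describe the principal symbols for which smooth null solutions exist for all lower-order terms. We also combine the main theorem with Bony's theorem \cite{Bony} to characterize the analytic systems with the unique continuation property. Section~\ref{examples} contains examples.

\section{Standard bases along a hypersurface}\label{bases}

Let $x=(x_1,\dots,x_d)$, $S=\{t=0\}$ and $\cO=\CC\{t,x\}$. Let $\cD$ be the ring of differential operators with coefficients in $\cO$, and let $N\subset\cD^q$ be the left submodule generated by the rows of $\mathcal P$. The order of a row is the largest order of its entries. A row $P$ of order $m$ has a symbol $\symb(P)\in\cO[\tau,\xi]^q$, homogeneous of degree $m$. The variety $\Char$ consists of the complex covectors at which the symbols of the local sections of $N$ do not span $\CC^q$. It is an analytic set whose fibres are algebraic cones (see \cite{Kashiwara}). The hypersurface $S$ is {\it characteristic} if $(0,x;1,0)\in\Char$ for all $x$.

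Put $\bar P(t,x,y)=\symb(P)(t,x;1,y)$. The elements $\bar P$ with $P\in N$ form a submodule $J\subset\cO[y]^q$, since the degrees of two symbols can be made equal by a power of $\tau$.

A {\it monomial} is an expression $t^ky^\alpha e_l$, where $e_1,\dots,e_q$ is the standard basis. Its degree is $k+|\alpha|$. We order the monomials by comparing the vectors
$$(k+|\alpha|,\ k,\ -\alpha_1,\dots,-\alpha_d,\ l)$$
lexicographically. This order $\prec$ is compatible with multiplication. Every element of $\cO[y]^q$ is a series of monomials with coefficients in $\CC\{x\}$. Its {\it leading monomial} is the least one whose coefficient is not identically zero.

By Noetherianity and Dickson's lemma there are finitely many non-zero $P_i\in N$, of orders $m_i$, with the following properties.
\begin{enumerate}
\item[(a)] Their symbols generate the module of symbols of $N$. Hence each $P\in N$ equals $\sum H_iP_i$ with $\ord H_i\leq\ord P-m_i$, and the elements $f_i=\bar P_i$ generate $J$.
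\item[(b)] The leading monomial of each non-zero element of $J$ is divisible by one of the leading monomials $\fm_i=t^{k_i}y^{\gamma_i}e_{l_i}$ of the $f_i$. Here $\gamma_i\in\NN^d$.
\end{enumerate}
From now on we allow denominators from $\CC\{x\}$, and we divide $P_i$ on the left by the leading coefficient of $f_i$. We put $\nu_i=\deg\fm_i$.

Call a pair $(i,j)$ {\it critical} if $i\neq j$, $l_i=l_j$ and $k_i\geq k_j$. For such a pair let $\gamma_{ij}$ be the componentwise maximum of $\gamma_i,\gamma_j$, and let $\fn_{ij}=t^{k_i}y^{\gamma_{ij}}e_{l_i}$.

\begin{lemma}\label{syzygy}
For each critical pair there is an identity
\begin{equation}\label{spair}
y^{\gamma_{ij}-\gamma_i}f_i-t^{k_i-k_j}y^{\gamma_{ij}-\gamma_j}f_j-\sum_hg_hf_h=0
\end{equation}
such that $t^ky^\alpha\fm_h\succ\fn_{ij}$ whenever $t^ky^\alpha$ occurs in $g_h$. Moreover, for some $n$ there is an identity $\sum_hH_hP_h=0$ with $\ord H_h\leq n-m_h$, in which the symbol of order $n-m_h$ of $H_h$, taken at $\tau=1$, is the total coefficient of $f_h$ in (\ref{spair}).
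\end{lemma}

\proof Let $\cA$ be the localization of $\cO[y]$ at $\CC\{x\}\setminus0$. It is a Noetherian ring. Put $\fa=(t,y)\subset\cA$. Denote by $f$ the sum of the first two terms of (\ref{spair}). All its monomials are greater than $\fn_{ij}$. Using (b), we cancel the leading monomial of $f$ by a monomial multiple of some $f_h$, and repeat. For any $\nu$, after finitely many steps the remainder lies in $\cA J\cap\fa^\nu\cA^q$. For large $\nu$ the Artin--Rees lemma shows that the remainder lies in $\fa^{1+\deg\fn_{ij}}J$. Since the $f_h$ generate $J$, this gives (\ref{spair}).

Homogenize (\ref{spair}) to a large degree $n$, and replace the coefficients by operators with these symbols. The resulting combination of the $P_h$ has order less than $n$. We clear the denominators, expand this combination by (a), and subtract the expansion. \bull

Let $c(x)$ be the product of the original leading coefficients and of all the denominators met so far. The constructed identities hold in a neighbourhood of the origin outside $\{c=0\}$. {\it We fix a real point $p\in S$ of this neighbourhood with $c(p)\neq0$ and move the origin to $p$.} The leading monomials do not change. All the coefficients are now holomorphic at the origin, and (\ref{system}) is equivalent to the equations $P_iu=0$.

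For $\alpha\in\NN^d$ and $1\leq l\leq q$ put
$$k(\alpha,l)=\min\{k_i:\ l_i=l,\ \gamma_i\leq\alpha\}\in\NN\cup\{\infty\}.$$
When this number is finite, fix an index $i(\alpha,l)$ at which the minimum is attained.

\begin{lemma}\label{determinant}
Suppose that $K=\sum_lk(0,l)$ is finite. Then there is a $q\times q$ matrix $Q$ of operators of an order $m\geq1$, whose rows are combinations of the $P_i$ and whose symbol is a scalar matrix $\Delta\cdot I$ with
$$\Delta(t,x;1,y)=t^K+(\mbox{terms of degree greater than $K$ in $t,y$}).$$
In this case $S$ is not proper at $p$. If $S$ is characteristic, then $K>0$.
\end{lemma}

\proof For $i=i(0,l)$ we have $\gamma_i=0$. By the definition of the order, the part of $f_i$ of the lowest degree is $t^{k_i}(e_l+\sum_{l'>l}c_{l'}(x)e_{l'})$. So the determinant $\Delta$ of the symbols of these $q$ rows has the stated form. To get $Q$, multiply the rows by operators whose symbols form the adjugate matrix. If the resulting order is $0$, multiply once more by $\partial_t$.

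We have $\Char\subset\{\Delta=0\}$. If $y=O(t)$, then $\Delta(t,x;1,y)=t^K(1+O(t))$. This implies the last two assertions. \bull

Assume henceforth that $S$ is characteristic. There are two cases.

\medskip
{\bf Case I.} $k(0,l_0)=\infty$ for some $l_0$. This holds whenever $S$ is proper at $p$.

{\bf Case II.} All $k(0,l)$ are finite, and $k(0,l_0)>0$ for some $l_0$.
\medskip

In either case we fix such an $l_0$.

\section{Series in derivatives and their norms}\label{series}

Let $a$ be a small real number. Denote by $\cG$ the space of germs at $a$ of distributions in $t$ supported in $\{t\geq a\}$. The operator $\partial_t$ is bijective on $\cG$; let $z$ be its inverse. Differential operators with coefficients holomorphic near $(a,0)$ act on $\cG[[x]]$. We write an element of this module uniquely as
\begin{equation}\label{expansion}
u=\sum_{\alpha\in\NN^d}\frac{x^\alpha}{\alpha!}\,\partial_t^{|\alpha|}(u)_\alpha,\qquad (u)_\alpha\in\cG,
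\end{equation}
and call $(u)_\alpha$ its {\it coefficients}. Let $y_j$ act as $z\partial_{x_j}$, and put $T_n=t-nz$. The operators $z,y_1,\dots,y_d$ commute. Since $z^nt=T_nz^n$, we have $y^\alpha t=T_{|\alpha|}y^\alpha$ and
\begin{equation}\label{action}
(zu)_\alpha=z(u)_\alpha,\quad (y_ju)_\alpha=(u)_{\alpha+1_j},\quad (x_ju)_\alpha=\alpha_jz(u)_{\alpha-1_j},\quad (tu)_\alpha=T_{|\alpha|}(u)_\alpha,
\end{equation}
where $1_j$ is the $j$-th unit multi-index.

Fix an integer $D\geq1$ which bounds the degrees of all $\fm_i$ and $\fn_{ij}$. Put $M=D+1$ and $\eta=1/(2D)$. The following data depend on a small $\delta>0$.

In Case I fix any $\kappa\geq M$ and put
$$a=0,\qquad \Omega=\Omega'=\Big\{0<|t|<\delta,\ |\arg t|<\frac{\pi}{3\kappa}\Big\},\qquad \rho=|t|e^{|t|^\eta},\qquad \varphi=e^{-t^{-\kappa}}.$$

In Case II put
$$a=-\delta,\qquad \Omega=\{|\Im t|<\Re t+\delta<2\delta\},\qquad \rho=\delta e^{24\Re t/\delta},\qquad \varphi=e^{t/\delta^M}.$$
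The triangle $\Omega$ contains the square $E=\{|\Re t|+|\Im t|\leq\delta/4\}$. We also use the domains
$$\Omega'=\Omega\setminus(E\cup[0,\delta)),\qquad \Omega''=\Omega\cap\{\Re t<\delta/2\}.$$
All three domains are simply connected. In each of them every point can be reached from $a$ along a path with $|dt|\leq\sqrt2\,d\Re t$. On $\Omega'$ we have $|t|>\delta/6$.

Let $O$ be any of these domains. We identify a bounded holomorphic function $U$ on $O$ with the element of $\cG$ which equals $U$ to the right of $a$ and $0$ to the left of $a$. Then $zU=\int_a^tU$. For real $\lambda$ put
$$|U|_\lambda=\sup_O\frac{|U|}{\rho^\lambda|\varphi|}.$$
Functions with $|U|_\lambda<\infty$ are bounded. Below $s$ runs over a bounded interval, fixed in advance and large enough for the finitely many operators which we use.

\begin{lemma}\label{onevariable}
For small $\delta$ and all integers $n\geq0$ the following holds, with $C$ independent of $n,s,\delta$.

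i) On each $O$ we have $n|zU|_{n+s+1}\leq C|U|_{n+s}$ and $|zU|_{n+s+M}\leq C|U|_{n+s}$.

ii) On $\Omega'$ the operator $T_n$ has a linear right inverse $T_n^{-1}$, independent of $s$, such that $|T_n^{-1}U|_{n+s-1-\eta}\leq C|U|_{n+s}$.
\end{lemma}

\proof Put $w=\rho^{n+s}|\varphi|$ and assume that $|U|\leq w$.

In Case I, along a ray with $r=|t|$,
$$r\frac{d}{dr}\log w=(n+s)(1+\eta r^\eta)+\kappa\cos(\kappa\arg t)\,r^{-\kappa}\geq n+\frac{r^{-\kappa}}4.$$
Integrating the derivative of $rw$, we get $|zU(t)|\leq|t|\,w(t)/(n+|t|^{-\kappa}/4)$. This proves i). For ii) set
$$T_n^{-1}U=\frac{d}{dt}\Big(t^n\int_0^t\zeta^{-n-1}U(\zeta)\,d\zeta\Big)=\frac Ut+nt^{n-1}\int_0^t\zeta^{-n-1}U(\zeta)\,d\zeta.$$
The function $r^{s-\eta}|\varphi|$ increases along rays. Therefore the last term is at most
$$C|t|^{n+s-1-\eta}|\varphi(t)|\int_0^{|t|}nr^{\eta-1}e^{nr^\eta}dr\leq\frac C\eta\,|t|^{n+s-1-\eta}e^{n|t|^\eta}|\varphi(t)|,$$
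as required.

In Case II the weight $w$ is an exponential function of $\Re t$, with the rate
$$24(n+s)/\delta+\delta^{-M}\geq24n/\delta+\delta^{-M}/2.$$
Hence $|zU|\leq\sqrt2\,w/(24n/\delta+\delta^{-M}/2)$. Since $e^{-24}\leq\rho/\delta\leq e^{24}$, this proves i). On $\Omega'$ the operator $nt^{-1}z$ has norm at most $6\sqrt2/24<1/2$ with respect to $|\cdot|_{n+s}$. So $T_n=t(1-nt^{-1}z)$ has an inverse of norm at most $12/\delta$, which proves ii). \bull

Next we choose weights which imitate the order $\prec$. For a large number $L$ put
$$R_j=L^{q((D+1)^d+(D+1)^{d-j})},\qquad [t^ky^\alpha e_l]=R^\alpha L^{-l}.$$
If $|\alpha|\leq D$, then $q^{-1}\log_LR^\alpha$ is the integer with the digits $|\alpha|,\alpha_1,\dots,\alpha_d$ in base $D+1$. Consequently,
\begin{equation}\label{weights}
[\fm']\leq[\fm]/L\qquad\mbox{if}\quad\fm\prec\fm',\quad\deg\fm=\deg\fm'\leq D.
\end{equation}

\begin{definition}
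$\cH_s=\cH_s(O)$ is the Banach space of the series (\ref{expansion}) whose coefficients are holomorphic on $O$ and satisfy
$$\|u\|_s=\sup_\alpha R^{-\alpha}\,|(u)_\alpha|_{|\alpha|+s}<\infty.$$
\end{definition}

We shall first take $L$ large and then $\delta$ small. The letter $C$ denotes constants independent of both. The constants $C_L$ may depend on $L$, but not on $\delta$. Formulas (\ref{action}) and Lemma~\ref{onevariable} give the following bounds for operator norms:
\begin{equation}\label{norms}
\begin{array}{lll}
y_j:\cH_s\to\cH_{s+1}\ \ (\leq R_j),\quad & t:\cH_s\to\cH_{s+1}\ \ (\leq C),\quad & x_j:\cH_s\to\cH_s\ \ (\leq C/L),\\[2pt]
z:\cH_s\to\cH_{s+M}\ \ (\leq C), & \multicolumn{2}{l}{\cH_{s+b}\hookrightarrow\cH_s\ \ (\leq(C\delta)^b),\quad b\geq0.}
\end{array}
\end{equation}
On $\Omega'$ the formula $(t^{-1}u)_\alpha=T_{|\alpha|}^{-1}(u)_\alpha$ defines a right inverse of $t$,
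\begin{equation}\label{inverse}
t^{-1}:\cH_s\to\cH_{s-1-\eta}\ \ (\leq C).
\end{equation}

Let $b(t,x)$ be a fixed function holomorphic near the origin. The operators $t$ and $x_j$ have small norms on $\cH_s$, so the Taylor series of $b$ converges to an operator on $\cH_s$ of norm at most $C$. This operator is the multiplication by $b$ in $\cG[[x]]$. Indeed, by Leibniz' rule each $(bu)_\alpha$ is a finite linear combination of terms $z^j(b'(t)(u)_\beta)$, where $j\geq0$ and $b'$ is a derivative of $b$ restricted to $x=0$. In such a formula one can pass to the limit.

\begin{lemma}\label{principal}
Let $H$ be a fixed scalar operator of order at most $n$, and let $\sum c_{k\alpha}(x)t^ky^\alpha$ be its symbol of order $n$ at $\tau=1$. Suppose that this symbol has no terms of degree less than an integer $e\leq D$. Then
$$z^nH=\sum_{k+|\alpha|=e}t^ky^\alpha c_{k\alpha}(x)+B,$$
where $B:\cH_s\to\cH_{s+e+1}$ has norm at most $C_L$ on each domain $O$.
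\end{lemma}

\proof Write $H$ with its coefficients on the right. Then $z^nH$ is a finite sum of terms $z^jy^\alpha b_{j\alpha}(t,x)$, and those with $j=0$ form the symbol. Expand each $b_{0\alpha}$ in $t$ by Taylor's formula with a remainder. By (\ref{norms}), the terms of degree greater than $e$ can be included in $B$. The same holds for all terms with a factor $z$, because $M\geq e+1$. Finally, $y^\alpha t^k-t^ky^\alpha$ is a sum of products of $t,y_j,z$, each of which contains $z$. \bull

\section{Constructing series solutions}\label{construction}

For $u\in\cH_0^q$ put $\|u\|=\max_lL^l\|u_l\|_0$ and $W_i=z^{m_i}P_iu$. Every monomial of $f_i$ of degree $\nu_i$ is divisible by $t^{k_i}$, by the definition of the order. Hence Lemma~\ref{principal} and (\ref{weights}), (\ref{norms}) yield
\begin{equation}\label{split}
W_i=t^{k_i}(y^{\gamma_i}u_{l_i}+A_iu)+B_iu,
\end{equation}
where on each domain $O$
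\begin{equation}\label{AB}
\|A_iu\|_{|\gamma_i|}\leq\frac CL\,[\fm_i]\,\|u\|,\qquad\|B_iu\|_{\nu_i+1}\leq C_L\|u\|.
\end{equation}
In particular, $W_i\in\cH_{\nu_i}$.

Call a coefficient $(W_i)_\beta$ {\it selected} if $i=i(\gamma_i+\beta,l_i)$. The selected coefficients correspond bijectively to the pairs $(\alpha,l)$ with $k(\alpha,l)<\infty$. We first prescribe only these coefficients.

Define an operator $\Psi$ on $\cH_0(\Omega')^q$ as follows. If $k(\alpha,l)=\infty$, put $((\Psi u)_l)_\alpha=0$. Otherwise put
$$((\Psi u)_l)_\alpha=(A_iu+t^{-k_i}B_iu)_\beta,\qquad i=i(\alpha,l),\quad\beta=\alpha-\gamma_i.$$
Since $k_i\eta\leq1/2$, the operator $t^{-k_i}$ maps $\cH_{\nu_i+1}$ into $\cH_{|\gamma_i|+1/2}$ by (\ref{inverse}). Thus
$$\|t^{-k_i}B_iu\|_{|\gamma_i|}\leq C_L\delta^{1/2}\|u\|.$$
We have $|\beta|+|\gamma_i|=|\alpha|$ and $R^\beta[\fm_i]=R^\alpha L^{-l}$. Therefore
$$\|\Psi\|\leq C/L+C_L\delta^{1/2}\leq1/2.$$

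Let $F\in\cH_0(\Omega')^q$ be the following vector, which does not depend on $x$:
$$F=\varphi\,e_{l_0}\ \ \mbox{in Case I},\qquad F=(\delta/t)^{k(0,l_0)}\varphi\,e_{l_0}\ \ \mbox{in Case II}.$$
From now on $u$ is the solution of $u+\Psi u=F$ in $\cH_0(\Omega')^q$. It satisfies $\|u\|\leq2\|F\|\leq C_L$. By (\ref{split}), the selected coefficient corresponding to $(\alpha,l)$ is $(W_i)_\beta=T_{|\beta|}^{k_i}(F_l)_\alpha$. So in Case I all the selected coefficients vanish, and $(u_{l_0})_0=\varphi$. In Case II all of them vanish except
\begin{equation}\label{source}
(W_{i_0})_0=\delta^{k_{i_0}}\varphi,\qquad i_0=i(0,l_0).
\end{equation}

We turn to the other coefficients.

\begin{lemma}\label{all}
In Case I all $W_i$ vanish. In Case II each $W_i$ belongs to $\cH_{\nu_i}(\Omega)$.
\end{lemma}

\proof On families $V=(V_h)\in\prod_h\cH_{\nu_h}(O)$ use the norm $\|V\|=\max_h\|V_h\|_{\nu_h}/[\fm_h]$. For a critical pair $(i,j)$, Lemma~\ref{syzygy} gives
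$$\sum_h(z^nH_h\partial_t^{m_h})W_h=0.$$
Apply Lemma~\ref{principal} to $H_h\partial_t^{m_h}$ with $e=\deg\fn_{ij}-\nu_h$. We obtain
\begin{equation}\label{relation}
y^{\gamma_{ij}-\gamma_i}W_i=t^{k_i-k_j}y^{\gamma_{ij}-\gamma_j}W_j+G_{ij}W.
\end{equation}
The operator $G_{ij}$ consists of the terms of degree $e$ of the $g_h$ and of the remainders $B$. The former are estimated by (\ref{weights}), and the latter take values in $\cH_{\deg\fn_{ij}+1}$. So on each domain $O$
\begin{equation}\label{G}
\|G_{ij}V\|_{\deg\fn_{ij}}\leq(C/L+C_L\delta)\,[\fn_{ij}]\,\|V\|.
\end{equation}

Suppose that $(W_i)_\beta$ is not selected. Put $\alpha=\gamma_i+\beta$ and $j=i(\alpha,l_i)$. Then $(i,j)$ is critical and $\beta'=\alpha-\gamma_{ij}\geq0$. The coefficient of (\ref{relation}) with the index $\beta'$ is
\begin{equation}\label{unselected}
(W_i)_\beta=T_{|\beta'|}^{k_i-k_j}(W_j)_{\alpha-\gamma_j}+(G_{ij}W)_{\beta'},
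\end{equation}
and here $(W_j)_{\alpha-\gamma_j}$ is selected.

Define $\Gamma V$ to have the coefficient $(G_{ij}V)_{\beta'}$ in each such place, and $0$ in the selected places. We have
$$|\beta'|+\deg\fn_{ij}=|\beta|+\nu_i,\qquad R^{\beta'}[\fn_{ij}]=R^\beta[\fm_i].$$
So (\ref{G}) gives $\|\Gamma\|\leq1/2$ on each domain $O$. By (\ref{unselected}), the family $W^0=W-\Gamma W$ is determined by the selected coefficients. In Case I it is zero. In Case II it has only finitely many non-zero coefficients, each a polynomial in $t$ times $\varphi$, so that $W^0\in\prod_h\cH_{\nu_h}(\Omega)$. On $\Omega'$ we have $W=\sum_{n\geq0}\Gamma^nW^0$, and this series also converges on $\Omega$. \bull

In Case II the vector $u$ thus solves the system modulo functions which are holomorphic across $t=0$. It remains to see that $u$ itself is not such a function.

\begin{lemma}\label{singular}
In Case II some coefficient $(u_l)_\alpha$ has no holomorphic extension from $\Omega'\cap\Omega''$ to $\Omega''$.
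\end{lemma}

\proof Suppose that all the coefficients extend. The weight $\rho^{|\alpha|}|\varphi|$ is the modulus of a holomorphic function without zeros. The bound for $(u_l)_\alpha$ on $\Omega'\cap\Omega''$ therefore holds on the slit by continuity, and on $E$ by the maximum principle. Hence $u\in\cH_0(\Omega'')^q$, still with $\|u\|\leq C_L$.

Put $k=k_{i_0}>0$. Since $\gamma_{i_0}=0$, we have $\nu_{i_0}=k$. Equations (\ref{split}) and (\ref{source}) give the following identity on $\Omega''$:
$$\delta^k\varphi=t^k\,(u_{l_0}+A_{i_0}u)_0+(B_{i_0}u)_0.$$
Set $t=0$, where $\varphi=1$ and $\rho=\delta$. By (\ref{AB}) we get $\delta^k\leq C_L\delta^{k+1}$. This is false for small $\delta$. \bull

\section{Null solutions}\label{null}

The number $L$ is now fixed, while $\delta$ may still be decreased. Let $v\in\cH_s(O)$, and let $O$ contain the closed disc of radius $r$ centred at $t$. Denote by $\rho_*$ the maximum of $\rho$ on this disc. By Cauchy's inequalities, the terms with $|\alpha|=n$ of the series (\ref{expansion}) for $v$ have total modulus at most
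\begin{equation}\label{cauchy}
\|v\|_s\,\max(\rho^s|\varphi|)\,\Big(\frac{\rho_*}r\sum_jR_j|x_j|\Big)^n,
\end{equation}
the maximum being taken over the disc. So the series converges in a polydisc in $x$ whose size depends only on $L$ and on a bound for $\rho_*/r$. Below $|x|=\max_j|x_j|$.

\begin{proposition}\label{smooth}
In Case I there is a null solution of Gevrey class $1+1/\kappa$ which is analytic for $t>0$ and whose support near $p$ is $\{t\geq0\}$.
\end{proposition}

\proof For $0<|t|<\delta/2$ and $|\arg t|<\pi/(6\kappa)$ we can take $r$ proportional to $|t|$. By (\ref{cauchy}), the vector $u$ is holomorphic on the product of this sector and a polydisc, and there $|u|\leq C'\exp(-\varepsilon|t|^{-\kappa})$ for some $C',\varepsilon>0$. By Lemma~\ref{all} it solves the system.

For real $t>0$, Cauchy's inequalities give, in a smaller neighbourhood,
$$|\partial_t^j\partial_x^\alpha u|\leq C_1^{1+j+|\alpha|}j!\,\alpha!\,t^{-j}e^{-\varepsilon_1t^{-\kappa}}\leq C_2^{1+j+|\alpha|}j!^{1+1/\kappa}\alpha!.$$
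So the extension of $u$ by zero to $t\leq0$ is a solution of the stated class. Since $u_{l_0}(t,0)=\varphi(t)\neq0$ and $u$ is analytic for $t>0$, the support is as claimed. \bull

In Case II take $r=\delta/10$ in (\ref{cauchy}). We obtain a number $b>0$, {\it independent of $\delta$}, with two properties. First, $u$ is holomorphic near $\{t=-\delta/2,\ |x|\leq b\}$. Second, by Lemma~\ref{all}, the functions $P_iu=\partial_t^{m_i}W_i$ extend holomorphically to a neighbourhood of $\{|t|\leq3\delta/5,\ |x|\leq b\}$. We now continue $u$ towards $t=0$.

\begin{lemma}\label{continuation}
In Case II, for small $\delta$, the vector $u$ continues holomorphically from $t=(\delta/2)e^{i\pi}$ to
$$0<|t|<3\delta/5,\qquad-\pi<\arg t<3\pi,\qquad|x|<b/2.$$
There $|u|\leq C'\exp(C'|t|^{-\mu})$ for some $C',\mu>0$.
\end{lemma}

\proof Take $Q$ from Lemma~\ref{determinant} and write $\Delta=\sum\Delta_\alpha(t,x)\tau^{m-|\alpha|}\xi^\alpha$. Then $\Delta_0$ is $t^K$ times a unit, and $t^{|\alpha|}\Delta_\alpha/\Delta_0=O(t)$ for $\alpha\neq0$. With $\theta=t\partial_t$ we therefore have
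$$t^m\Delta_0^{-1}Q=\theta^m-\sum_{j<m,\ j+|\alpha|\leq m}a_{j\alpha}(t,x)\,\theta^j\partial_x^\alpha.$$
The matrices $a_{j\alpha}$ have at most poles on $t=0$, and $a_{j\alpha}=O(t)$ when $j+|\alpha|=m$. Decreasing $b$ once, we may assume that all the coefficients involved are defined for $|x|\leq b$. The vector $Qu$ is holomorphic across $t=0$.

Let $v$ be the vector with the components $t^{|\alpha|/m}\theta^j\partial_x^\alpha u$, where $j+|\alpha|<m$. In the variable $\zeta=\log t$ it satisfies a system
$$\partial_\zeta v=\sum_jX_j\,\partial_{x_j}v+Yv+g.$$
Here $|X_j|\leq C|t|^{1/m}$ with $C$ independent of $\delta$, and $|Y|+|g|\leq C'|t|^{-\mu}$ for some $\mu>0$.

Solve this system by Picard iteration, starting from the values of $v$ at $\zeta_0=\log(\delta/2)+i\pi$. We integrate along the segments $[\zeta_0,\zeta]$ in the half-strip $\Re\zeta<\log(3\delta/5)$, $|\Im\zeta-\pi|<2\pi$. Along such a segment
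$$I_1=\int\sum_j\sup_x|X_j|\,|d\zeta|\leq C\delta^{1/m},\qquad I_2=\int\sup_x|Y|\,|d\zeta|\leq C'|t|^{-\mu}.$$
The initial term $v(\zeta_0)+\int g\,d\zeta$ is $O(|t|^{-\mu})$. Consider the iterated integrals which contain $n$ factors $\sum X_j\partial_{x_j}$ and $n'$ factors $Y$, in all possible orders. Apply Cauchy's inequality $n$ times, with the step $b/(2n)$. For $|x|\leq b/2$ the sum of these integrals is at most
$$C'|t|^{-\mu}\,\Big(\frac{2n}b\Big)^n\,\frac{I_1^n}{n!}\,\frac{I_2^{n'}}{n'!}.$$
For small $\delta$ we have $2eI_1/b\leq1/2$. Then the Picard series converges and obeys the stated bound. Its sum coincides with $v$ near $\zeta_0$, by the uniqueness part of the Cauchy--Kowalevski theorem. Its component with $j=0$, $\alpha=0$ is the required continuation. \bull

Restrict $u$ to $0<\arg t<2\pi$ and form the hyperfunction
$$\tilde u(t,x)=u(t+i0,x)-u(t-i0,x).$$
It vanishes for $t<0$. It is analytic for $t>0$, since $u$ continues across the slit from both sides. It solves the system, since each $P_iu$ is holomorphic across $\Im t=0$. Boundary values of holomorphic functions bounded by $C'\exp(C'|\Im t|^{-\mu})$ are Gevrey ultradistributions \cite[\S11]{Komatsu73}, so $\tilde u$ is one.

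Suppose that $\tilde u$ vanishes near a real point $(0,x')$ with $|x'|<b/2$. By the edge of the wedge theorem, $u$ extends holomorphically to a neighbourhood of this point. The jump of $u$ across the slit then vanishes identically, by analytic continuation. For the same reason the coefficients of the negative powers of $t$ in the Laurent series of $u$ vanish identically. Thus $u$ is holomorphic for $|t|<3\delta/5$, $|x|<b/2$.

On the connected set $\Omega'\cap\{|t|<3\delta/5\}$ we have $\partial_t^{|\alpha|}(u_l)_\alpha=\partial_x^\alpha u_l(t,0)$. Hence every $(u_l)_\alpha$ extends to the disc $|t|<3\delta/5$. This disc contains $\Omega''\setminus\Omega'$, which contradicts Lemma~\ref{singular}. So $\supp\tilde u$ contains a neighbourhood of $p$ in $S$.

The number $\kappa$ in Proposition~\ref{smooth} can be arbitrarily large, and the two sides of $S$ are interchanged by $t\mapsto-t$. We have arrived at the main result.

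\begin{theorem}\label{main}
Let a real analytic hypersurface $S$ be characteristic for a linear system (\ref{system}) with real analytic coefficients. Then every point of $S$ has a connected neighbourhood in $S$, and an analytic function $c\not\equiv0$ on it, such that the following holds at each point $p$ with $c(p)\neq0$ and for each side of $S$.

i) There is a null solution at $p$ which is a Gevrey ultradistribution, is analytic outside $S$, and whose support contains a neighbourhood of $p$ in $S$.

ii) If $S$ is proper at $p$, then for every $\sigma>1$ there is a null solution at $p$ which is a function of Gevrey class $\sigma$ and whose support near $p$ is the whole closed side.
\end{theorem}

Together with Holmgren's theorem and the closedness of $\Char$, this gives

\begin{corollary}
A real analytic hypersurface is characteristic for (\ref{system}) if and only if hyperfunction null solutions exist at a dense set of its points.
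\end{corollary}

\section{Applications}\label{applications}

\subsection{Smooth null solutions of a single equation}

Let $P\neq0$ be a scalar operator of order $m$, and let $S=\{t=0\}$ be connected. Let $r$ be the least degree in $(t,y)$ which occurs in $\bar P$. Write the part of $\bar P$ of this degree as
$$t^k\chi(x,y)+O(t^{k+1}),\qquad\chi\not\equiv0,$$
where $\chi$ is a form of degree $r-k$ in $y$. The hypersurface $S$ is characteristic if and only if $r\geq1$.

\begin{corollary}\label{scalar}
Let $r\geq1$, and let $p=(0,x_0)$ be a point with $\chi(x_0,\cdot)\neq0$. Then every analytic operator with the same principal symbol as $P$ has an ultradistribution null solution at $p$. All these operators have $C^\infty$ null solutions at $p$ if and only if $k<r$, and this happens if and only if $S$ is proper at $p$.
\end{corollary}

\proof After a real linear change of $x$ we may assume that $\chi(x_0;1,0,\dots,0)\neq0$. In Section~\ref{bases} one can then take the given operator as the only $P_i$. Its leading monomial is $t^ky_1^{r-k}$, its leading coefficient does not vanish at $p$, and there are no critical pairs. So the construction applies at $p$. Case I occurs exactly when $k<r$.

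If $k<r$, then as $t\to0$ the function $t^{-r}\bar P(t,x_0;t\lambda,0,\dots,0)$ tends to a non-constant polynomial in $\lambda$. By Hurwitz' theorem it has bounded zeros, so $S$ is proper at $p$.

Let $k=r$. Then $S$ is not proper at $p$, by Lemma~\ref{determinant}. Take the operator with the given symbol and with no lower-order terms in the coordinates $(t,x)$. Divide it by a unit and by $t^{r-r'}$, where $r'=\min(r,m)$. It becomes
$$t^{r'}\partial_t^m+\sum_{1\leq|\alpha|\leq m}t^{\max(0,\,r'+1-|\alpha|)}\,b_\alpha(t,x)\,\partial_t^{m-|\alpha|}\partial_x^\alpha$$
with analytic $b_\alpha$. This operator is Fuchsian in the sense of \cite{BG}. By the uniqueness theorem of that paper, its $C^\infty$ solutions which are flat on $S$ vanish near $S$. \bull

\subsection{A criterion for unique continuation}

We need the normal set of a closed subset $F$ of a manifold. It consists of the non-zero covectors $\pm df(p)$, where $p\in F$, $f\in C^2$ is real, and $f\leq f(p)$ on $F$. Let $\Sigma$ be its closure in the cotangent bundle without the zero section. We use three known facts.

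\begin{enumerate}
\item[(1)] $\Sigma$ projects onto $\partial F$ (see \cite[Proposition 8.5.8]{H1}).
\item[(2)] If two smooth functions vanish on $\Sigma$, then so does their Poisson bracket (Bony \cite{Bony}; see \cite[Corollary 8.5.10]{H1}).
\item[(3)] If $F$ is the support of a hyperfunction solution of (\ref{system}), then $\Sigma\subset\Char$. This is Holmgren's theorem.
\end{enumerate}

The implication a)$\Rightarrow$b) below is a consequence of these facts. The new part is its converse.

\begin{theorem}\label{ucp}
For a linear system with real analytic coefficients on a manifold of dimension $n$ the following conditions are equivalent:

a) no germ of a real analytic hypersurface is characteristic;

b) for every connected open set $X$ and every hyperfunction solution $u$ on $X$, either $\supp u=X$, or $\supp u$ has $(n-1)$-dimensional Hausdorff measure zero.

In particular, property b) depends only on the real points of the characteristic variety.
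\end{theorem}

\proof If a) fails, the solution from Theorem~\ref{main} i) violates b).

Assume a), and let $F=\supp u\neq X$. Fix a point of $\Sigma$ and consider the smallest germ of a complex analytic set at this point which contains $\Sigma$. By (3) this germ lies in $\Char$. By (2) its ideal is closed under Poisson brackets, so it is coisotropic at its regular points.

Let $V$ be an irreducible component of the germ, and let $r$ be the generic rank of the projection of $V$ to the base. By minimality, $\Sigma\cap V$ lies in no proper analytic subset of $V$. Hence $V$ is invariant under complex conjugation. Moreover, some point of $\Sigma$ is regular on $V$, lies on no other component, and has rank $r$. Near this point the real points of $V$ form a real analytic coisotropic manifold $V_\RR\subset\Char$, whose projection has constant rank $r$.

Suppose that $r=n$. Then $V_\RR$ is an involutive system of first-order equations for one function. By the Hamilton--Jacobi theory it contains the graph of $df$ for a local analytic function $f$ with $df\neq0$. The level sets of $f$ are characteristic, contrary to a).

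Suppose that $r=n-1$. Then $V_\RR$ projects onto a piece of a hypersurface $\{t=0\}$. The Hamiltonian field of $t$, which is $\pm\partial_\tau$, is tangent to $V_\RR$. So over each point of this piece $\Char$ contains a segment parallel to $dt$. The fibres of $\Char$ are algebraic cones, hence they contain $dt$. This again contradicts a).

Thus $r\leq n-2$. The projection of $V$ then lies in a countable union of complex manifolds of dimension at most $n-2$ (see \cite[\S3.8]{Chirka}). Their real points have $(n-1)$-dimensional measure zero. Countably many such germs cover $\Sigma$, so by (1) the set $\partial F$ has $(n-1)$-dimensional measure zero. A closed set with this property does not disconnect $X$. Therefore $F$ has no interior points, and $F=\partial F$. \bull

\section{Second-order operators and examples}\label{examples}

Consider in the plane the operator
$$P=t^ia(t,x)\,\partial_t^2+t^jb(t,x)\,\partial_t\partial_x+t^kc(t,x)\,\partial_x^2+P',$$
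where $a,b,c$ do not vanish at the origin and $P'$ is any analytic operator of order at most $1$. An exponent $\infty$ means that the term is absent; at least one of the three terms is present. The three terms of $\bar P$ have the degrees $i$, $j+1$, $k+2$. The line $t=0$ is characteristic if and only if $i\geq1$, and then $P$ has an ultradistribution null solution at the origin. By Corollary~\ref{scalar}, it has a smooth one for every $P'$ if and only if
$$i\geq\min(j+1,\,k+2).$$

For instance, $t^2\partial_t^2+\partial_x^2+P'$ always has Gevrey null solutions, although it is elliptic outside the line $t=0$. The operator $t\partial_t^2+\partial_x^2$ has no smooth null solutions.

The two remaining examples show that the restrictions in Theorem~\ref{main} i) are necessary.

\begin{remark}\label{exceptional}
The plane $t=0$ in $\RR^3$ is characteristic and everywhere proper for the equation $(x_1\partial_{x_2}-x_2\partial_{x_1})u=u$. The rotation by $2\pi$ about the $t$-axis multiplies any hyperfunction solution on a ball centred at the origin by $e^{2\pi}$. So there is no non-zero solution near the origin.
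\end{remark}

\begin{remark}\label{distribution}
The equation $t^3\partial_tu+2u=0$ has no distribution null solution. For $t>0$ its solutions are $v(x)e^{1/t^2}$, and these extend to distributions across $t=0$ only if $v=0$. On distributions supported in $\{t=0\}$ the operator $t^3\partial_t$ is locally nilpotent, so $t^3\partial_t+2$ is injective there.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BG}
M.~S.~Baouendi, C.~Goulaouic, {\em Cauchy problems with characteristic initial hypersurface}, Comm. Pure Appl. Math., {\bf 26} (1973), 455--475.
\bibitem{Bony}
J.-M.~Bony, {\em Une extension du th\'eor\`eme de Holmgren sur l'unicit\'e du probl\`eme de Cauchy}, C. R. Acad. Sci. Paris S\'er. A, {\bf 268} (1969), 1103--1106.
\bibitem{BS}
J.-M.~Bony, P.~Schapira, {\em Propagation des singularit\'es analytiques pour les solutions des \'equations aux d\'eriv\'ees partielles}, Ann. Inst. Fourier, {\bf 26} (1976), 81--140.
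\bibitem{Chirka}
E.~M.~Chirka, {\em Complex analytic sets}, Kluwer, 1989.
\bibitem{Grauert}
H.~Grauert, {\em \"Uber die Deformation isolierter Singularit\"aten analytischer Mengen}, Invent. Math., {\bf 15} (1972), 171--198.
\bibitem{HN}
H.~Hauser, L.~Narv\'aez-Macarro, {\em Continuous division of differential operators}, Ann. Inst. Fourier, {\bf 51} (2001), 769--778.
\bibitem{H63}
L.~H\"ormander, {\em Linear partial differential operators}, Springer, 1963.
\bibitem{H1}
L.~H\"ormander, {\em The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.
\bibitem{Igari}
K.~Igari, {\em Non-unicit\'e dans le probl\`eme de Cauchy caract\'eristique. Cas de type de Fuchs}, J. Math. Kyoto Univ., {\bf 25} (1985), 341--355.
\bibitem{Kashiwara}
M.~Kashiwara, {\em $D$-modules and microlocal calculus}, Amer. Math. Soc., 2003.
\bibitem{Komatsu73}
H.~Komatsu, {\em Ultradistributions I. Structure theorems and a characterization}, J. Fac. Sci. Univ. Tokyo Sect. IA, {\bf 20} (1973), 25--105.
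\bibitem{Komatsu76}
H.~Komatsu, {\em Irregularity of characteristic elements and construction of null-solutions}, J. Fac. Sci. Univ. Tokyo Sect. IA, {\bf 23} (1976), 297--342.
\bibitem{Mandai}
T.~Mandai, {\em Existence of distribution null-solutions for every Fuchsian partial differential operator}, J. Math. Sci. Univ. Tokyo, {\bf 5} (1998), 1--18.
\bibitem{Mizohata}
S.~Mizohata, {\em Solutions nulles et solutions non analytiques}, J. Math. Kyoto Univ., {\bf 1} (1962), 271--302.
\bibitem{Ouchi}
S.~\=Ouchi, {\em Existence of singular solutions and null solutions for linear partial differential operators}, J. Fac. Sci. Univ. Tokyo Sect. IA, {\bf 32} (1985), 457--498.
\bibitem{Persson}
J.~Persson, {\em Non-uniqueness in the characteristic Cauchy problem when the coefficients are analytic}, Matematiche (Catania), {\bf 27} (1972), 145--152.
\bibitem{Petrowsky}
I.~G.~Petrowsky, {\em On some problems of the theory of partial differential equations}, Uspekhi Mat. Nauk, {\bf 1} (1946), no.~3--4, 44--70.
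\end{thebibliography}
\end{document}
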